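\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[vmargin=3.2cm,hmargin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{openproblem}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\defeq}{\coloneqq}
\newcommand{\Nset}{\mathbb{N}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Sset}{\mathbb{S}}
\newcommand{\Bset}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\lifting}[1]{\widetilde{#1}}
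\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[Singularities of harmonic maps and noncompact coverings]{Singularities of minimizing harmonic maps into manifolds with noncompact covering spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a compact Riemannian manifold $\cN$, a minimizing harmonic map from the three-dimensional ball into $\cN$ whose boundary values have Dirichlet energy at most $E \ge 2$ is shown to have at most $\exp (C E/(\ln E)^2)$ singular points. A target with a noncompact universal covering is constructed for which this growth is attained, up to the value of the constant $C$. In particular the linear law of Almgren and Lieb, which holds when the fundamental group is finite, does not extend to general targets, and neither does any polynomial bound.
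\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a compact connected Riemannian manifold $\cN$ without boundary and a bounded open set $\Omega \subset \Rset^3$ with Lipschitz boundary, a map $u \in W^{1, 2} (\Omega, \cN)$ is a \emph{minimizing harmonic map} whenever it minimizes $\int_\Omega \abs{Du}^2$ among the maps of $W^{1, 2} (\Omega, \cN)$ that have the same trace. Its \emph{singular set} $\sing u$ consists of the points of $\Omega$ near which $u$ is not smooth. Schoen \& Uhlenbeck \cite{SU1,SU2} have proved that $\sing u$ is locally finite in $\Omega$, that there is a constant $\varepsilon_0 > 0$ depending only on $\cN$ for which
\begin{equation}
\label{eq_epsilon}
 \lim_{r \to 0} \frac{1}{r} \int_{B_r (a)} \abs{Du}^2 \ge \varepsilon_0 \qquad \text{for every } a \in \sing u,
\end{equation}
and that $u$ is smooth up to the boundary near every point around which $\partial \Omega$ and the trace are smooth.

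The \emph{counting problem} asks how many singular points can be produced by boundary values of a given energy. It was solved by Almgren \& Lieb for $\cN = \Sset^2$ \cite{AL} and by Mazowiecka, Mi\'skiewicz \& Schikorra when the universal covering space $\lifting{\cN}$ is \emph{compact} \cite[th.\ 1.2]{MMS}. On the unit ball $\Bset^3$ their \emph{linear law} reads as follows.

\begin{theorem}
\label{theorem_linear}
If $\pi_1 (\cN)$ is finite, then there exists a constant $C \in (0, \infty)$ such that every minimizing harmonic map $u \in W^{1, 2} (\Bset^3, \cN)$ with trace $\varphi \in W^{1, 2} (\Sset^2, \cN)$ satisfies
\[
 \# \sing u \le C \int_{\Sset^2} \abs{D \varphi}^2.
\]
\end{theorem}

The proof of Theorem~\ref{theorem_linear} rests on a universal interior bound on the energy of minimizers, which goes back to Hardt, Kinderlehrer \& Lin \cite{HKL} and is obtained by lifting the map to $\lifting{\cN}$.

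When the covering space $\lifting{\cN}$ is \emph{not compact} there is no such bound, as the minimizers $x \mapsto e^{i \lambda x_1} \in \Sset^1$ show. These maps are smooth, and so they do not rule out the linear law. The question of the validity of a similar bound for other targets is raised in \cite[\S 1]{MMS}, where the case of an infinite fundamental group is left out of the theorem and deferred to the final remarks. For a general target, the estimate of Naber \& Valtorta \cite{NV} bounds the number of singular points in $B_1$ by some constant $C (\cN, \Lambda)$ when $u$ is minimizing in $B_2$ with energy at most $\Lambda$. It involves compactness arguments and comes with no rate in $\Lambda$.

\medskip

Our first result is an estimate that holds for every target.

\begin{theorem}
\label{theorem_upper}
Let $\cN$ be a compact Riemannian manifold. There exists a constant $C \in (0, \infty)$ such that if $E \in [2, \infty)$, if $u \in W^{1, 2} (\Bset^3, \cN)$ is a minimizing harmonic map and if its trace $\varphi$ satisfies $\int_{\Sset^2} \abs{D \varphi}^2 \le E$, then
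\begin{equation}
\label{eq_upper}
 \# \sing u \le \exp \Bigl(\frac{C E}{(\ln E)^2}\Bigr).
\end{equation}
\end{theorem}

Our second result is that \eqref{eq_upper} is optimal, including the power of the logarithm.

\begin{theorem}
\label{theorem_lower}
There exist a compact connected Riemannian manifold $\cN$ and a constant $c \in (0, \infty)$ such that for every $E$ large enough, there is a minimizing harmonic map $u \in W^{1, 2} (\Bset^3, \cN)$ whose trace $\varphi$ is smooth and for which
\[
 \int_{\Sset^2} \abs{D \varphi}^2 \le E \qquad \text{and} \qquad \# (\sing u \cap B_{1/2}) \ge \exp \Bigl(\frac{c E}{(\ln E)^2}\Bigr).
\]
\end{theorem}

The linear law is thus false for general targets, and Theorems~\ref{theorem_upper} and~\ref{theorem_lower} identify the law that replaces it. They also determine, in three dimensions, the worst possible growth of the constant of Naber \& Valtorta. Indeed, Theorem~\ref{theorem_upper} applied on a ball chosen by Fubini's theorem gives $C (\cN, \Lambda) \le \exp (C \Lambda/(\ln \Lambda)^2)$ for $\Lambda \ge 2$, whereas the maps of Theorem~\ref{theorem_lower} satisfy $\int_{\Bset^3} \abs{Du}^2 \le E$, by comparison with $\varphi (x/\abs{x})$.

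\medskip

The contrast between compact and noncompact coverings also appears in Van Schaftingen's analysis of liftings to noncompact covering spaces \cite{VS}. There, linear estimates fail only through the large oscillations of the lifting. These are controlled by cutting a curve each time that its lifting has moved by a distance $\delta$ below the injectivity radius and by bounding the number of pieces by the energy \cite[lem.\ 2.3 \& 4.5]{VS}, which leads to an optimal nonlinear estimate \cite[th.\ 1.8]{VS}.

Our upper bound also involves a cutting, of loops into short arcs, and we record the pieces as well as their number. A loop of energy $R^2$ is then described by a word with $CR$ letters. Although the energy needed to fill such a loop can be huge, it takes essentially at most $e^{CR}$ values (Proposition~\ref{proposition_values}). On the other hand, a minimizer can carry singular points at comparable densities at two places only if its density drops or if its energy concentrates on a line. In the latter case the density is twice the filling energy of a short loop (Proposition~\ref{proposition_density}). Since most numbers between $0$ and $E$ are far from all the filling energies of loops with $R \le c \ln E$, a splitting of the singular set typically lowers the density by $c (\ln E)^2$. This accounts for \eqref{eq_upper}.

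For Theorem~\ref{theorem_lower}, we construct minimal discs of energy $k \ln k$ whose lifting travels a distance $k$, and which therefore have an exponentially small core (Proposition~\ref{proposition_discs}). A minimizer that stays close to the product of such a disc with an interval is then forced to make exponentially many jumps along the core.

Several ideas are borrowed. In the upper bound, the detection of an invariant direction from two points of almost constant density is the cone splitting of Cheeger \& Naber \cite{CN}, the analysis of concentration on a line follows Lin \cite{Lin}, and the competitor is a variant of the dipole of Brezis, Coron \& Lieb \cite{BCL}. Counting short loops in order to bound a filling is a familiar argument in geometric group theory \cite{Gromov}. In the lower bound, the discs are modelled on the diagrams made of a hub and concentric rings of Sapir, Birget \& Rips \cite{SBR}, their target is obtained by a reflection trick in the spirit of Davis \cite{Davis}, and a flow is built into the metric as in Ma\~n\'e's Lagrangians \cite{Mane}.

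\medskip

In higher dimensions, adding dummy variables to the maps of Theorem~\ref{theorem_lower} shows that the constant of Naber \& Valtorta grows at least as fast as in three dimensions. Our upper bound is only proved in dimension three.

\begin{openproblem}
If $m \ge 4$ and if $u$ is a minimizing harmonic map on $B_2 \subset \Rset^m$ with energy at most $\Lambda \ge 2$, does one have $\mathcal{H}^{m - 3} (\sing u \cap B_1) \le \exp (C \Lambda/(\ln \Lambda)^2)$?
\end{openproblem}

The target of Theorem~\ref{theorem_lower} has dimension $13$, and its construction involves an exponentially distorted loop.

\begin{openproblem}
Determine the optimal growth in Theorem~\ref{theorem_upper} among the targets that have a given infinite fundamental group, for instance $\Zset^n$.
\end{openproblem}

\section{Estimate on the number of singularities}

This section contains the proof of Theorem~\ref{theorem_upper}. We fix $u$, $\varphi$ and $E$ as in its statement. Since $E$ can be increased, we assume that it is larger than a constant depending on $\cN$. The constants $C$ and $c$ depend only on $\cN$ and can change from line to line.

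\subsection{Filling energies of short loops}
The \emph{filling energy} of a loop $\gamma \in W^{1, 2} (\Sset^1, \cN)$ is
\[
 \cF (\gamma) \defeq \inf \Bigl\{\int_{\Bset^2} \abs{Dv}^2 \;\Big\vert\; v \in W^{1, 2} (\Bset^2, \cN) \text{ has trace } \gamma\Bigr\} \in [0, \infty];
\]
the infimum is achieved when it is finite. If a homotopy $H \in W^{1, 2} (\Sset^1 \times (0, \ell), \cN)$ has traces $\gamma_0$ and $\gamma_1$, then it can be glued to a disc in logarithmic polar coordinates, and by conformal invariance
\begin{equation}
\label{eq_gluing}
 \cF (\gamma_1) \le \cF (\gamma_0) + \int_{\Sset^1 \times (0, \ell)} \abs{DH}^2.
\end{equation}
A loop of small energy can be contracted in normal coordinates, so that
\begin{equation}
\label{eq_small_loop}
 \cF (\gamma) \le C \int_{\Sset^1} \abs{\gamma'}^2 \qquad \text{whenever} \qquad \int_{\Sset^1} \abs{\gamma'}^2 \le c.
\end{equation}
For larger loops we do not bound $\cF$, but we show that it takes few values.

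\begin{proposition}
\label{proposition_values}
For every $R \in [1, \infty)$ there exists a set $V_R \subset [0, \infty)$ such that $\# V_R \le e^{CR}$ and such that if $\int_{\Sset^1} \abs{\gamma'}^2 \le R^2$ and $\cF (\gamma) < \infty$, then
\[
 \dist (\cF (\gamma), V_R) \le C R^2.
\]
\end{proposition}

\begin{proof}
The length $\ell$ of $\gamma$ is at most $3R$. We write $\gamma = \bar\gamma \circ \phi$, where $\bar\gamma$ has constant speed and $\phi : [0, 2\pi] \to [0, 2\pi]$ is nondecreasing and onto. The homotopy $(\alpha, \lambda) \mapsto \bar\gamma ((1 - \lambda) \phi (\alpha) + \lambda \alpha)$ has partial derivatives bounded by $\abs{\gamma' (\alpha)} + \ell$, and thus energy at most $C R^2$.

We fix $\delta > 0$ such that $10 \delta$ is smaller than the injectivity radius of $\cN$, and a finite set $N \subset \cN$ that is $\delta$-dense. We cut $\bar\gamma$ into $n \defeq \lceil 3R/\delta \rceil$ equal pieces, whose lengths are at most $\delta$. We replace each cutting point by a nearest point of $N$ and we join the consecutive points by minimizing geodesics. The resulting polygon has speed at most $CR$ and stays within a distance $5 \delta$ of $\bar\gamma$, so that the geodesic homotopy between these two loops has energy at most $C R^2$. There are at most $(\# N)^n$ polygons. In view of \eqref{eq_gluing}, we can take for $V_R$ the set of their finite filling energies.
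\end{proof}

\subsection{Monotonicity up to the boundary}
We consider the stress tensor
\[
 T \defeq \abs{Du}^2 \operatorname{id} - 2 \, Du^{*} Du .
\]
It is divergence-free in $\Bset^3$, and the next estimate of Rellich--Pohozaev type controls the force that it exerts on the boundary.

\begin{lemma}
\label{lemma_force}
There exists a vector measure $f$ on $\Sset^2$ such that $\abs{f} (\Sset^2) \le 9 E$ and such that for every Lipschitz vector field $X : \Rset^3 \to \Rset^3$,
\begin{equation}
\label{eq_force}
 \int_{\Bset^3} T : DX = \int_{\Sset^2} X \cdot \dd f.
\end{equation}
\end{lemma}

\begin{proof}
Let $X \in C^\infty_c (\Rset^3, \Rset^3)$ satisfy $X (x) \cdot x > 0$ on $\Sset^2$, and let $\Phi_t$ be its flow. We extend $u$ to a neighbourhood of $\overline{\Bset^3}$ by setting $u (\Phi_t (x)) \defeq \varphi (x)$ for $x \in \Sset^2$ and $t > 0$ small. On the outer side of $\Sset^2$ the derivative of the extension vanishes in the direction $X$, and its norm is therefore at most $\abs{D \varphi} \abs{X}/(X \cdot x)$. For $t > 0$ small, the map $u \circ \Phi_t$ has trace $\varphi$, and by a change of variable
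\[
 \int_{\Bset^3} \abs{D (u \circ \Phi_t)}^2 \le \int_{\Bset^3} \abs{Du}^2 - t \int_{\Bset^3} T : DX + t \int_{\Sset^2} \abs{D \varphi}^2 \frac{\abs{X}^2}{X \cdot x} + O (t^2).
\]
By minimality, $\int_{\Bset^3} T : DX \le \int_{\Sset^2} \abs{D \varphi}^2 \abs{X}^2/(X \cdot x)$. If $Y$ is smooth and $\abs{Y} \le 1$ on $\Sset^2$, we take $X (x) = 2x \pm Y (x)$ near $\overline{\Bset^3}$. Since the trace of $T$ is $\abs{Du}^2 \ge 0$, we get $\abs{\int_{\Bset^3} T : DY} \le 9E$. The Riesz representation theorem gives \eqref{eq_force} for smooth fields, and the Lipschitz case follows by mollification.
\end{proof}

We define the measure $\mu \defeq \abs{f} + \abs{D \varphi}^2 \mathcal{H}^2$ on $\Sset^2$, whose mass is at most $10 E$. For $a \in \Bset^3$ and $r > 0$ we set
\[
 \theta (a, r) \defeq \frac{1}{r} \int_{B_r (a) \cap \Bset^3} \abs{Du}^2,
 \qquad
 P (a, r) \defeq \frac{1}{r^3} \int_{B_r (a) \cap \Bset^3} \abs{Du (x) [x - a]}^2 \dif x,
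\]
and we let $q_a (x) \defeq 2 \abs{Du (x) [x - a]}^2/\abs{x - a}^3$ in $\Bset^3$ and $q_a \defeq 0$ elsewhere. For the field $X_r (x) \defeq (x - a)/\max \{\abs{x - a}, r\}$, we have $T : D X_r = \abs{Du}^2/r$ in $B_r (a)$ and $T : D X_r = q_a$ outside. Testing \eqref{eq_force} with $X_r$, and with $X_r - X_R$ for $r < R$, we obtain
\begin{gather}
\label{eq_global}
 \theta (a, r) + \int_{\Rset^3 \setminus B_r (a)} q_a \le 9E,\\
\label{eq_monotonicity}
 \Bigl\lvert \theta (a, R) - \theta (a, r) - \int_{B_R (a) \setminus B_r (a)} q_a \Bigr\rvert \le \mu (B_R (a)).
\end{gather}
In particular the limit $\theta (a, 0)$ exists. We will work with the \emph{density}
\[
 \vartheta (a, r) \defeq \theta (a, 0) + \int_{B_r (a)} \Bigl(1 - \frac{\abs{x - a}^3}{r^3}\Bigr) q_a (x) \dif x,
\]
which is nondecreasing in $r$ even when the ball meets $\Sset^2$. By its definition, \eqref{eq_global} and \eqref{eq_monotonicity},
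\begin{gather}
\label{eq_pinching}
 0 \le \vartheta (a, r) \le 9E, \qquad P (a, r) \le \vartheta (a, 2r) - \vartheta (a, r),\\
\label{eq_theta_vartheta}
 \abs{\vartheta (a, r) - \theta (a, r)} \le \mu (B_r (a)) + 2 P (a, r).
\end{gather}

\subsection{Density of almost invariant maps}
The following proposition is the main analytical tool for Theorem~\ref{theorem_upper}. It is essential that its constant does not depend on the energy.

\begin{proposition}
\label{proposition_density}
There exist constants $\varrho_0 \in (0, \frac{1}{4})$ and $C \in (0, \infty)$ such that if $a \in \Bset^3$, if $e \in \Sset^2$, if $0 < r \le \varrho \le \varrho_0$ and if
\begin{equation}
\label{eq_sigma}
 \sigma \defeq \mu (B_r (a)) + P (a, r) + \frac{1}{r} \int_{B_r (a) \cap \Bset^3} \abs{Du [e]}^2,
\end{equation}
then there is a loop $\gamma \in W^{1, 2} (\Sset^1, \cN)$ satisfying
\[
 \int_{\Sset^1} \abs{\gamma'}^2 \le C \sigma \qquad \text{and} \qquad \abs{\vartheta (a, r) - 2 \cF (\gamma)} \le C \Bigl(\varrho \, \vartheta (a, r) + \frac{\sigma}{\varrho^4}\Bigr).
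\]
\end{proposition}

\begin{proof}
\emph{Step 1. Normalization.}
We write $\vartheta \defeq \vartheta (a, r)$ and, replacing $e$ by $-e$ if needed, we assume that $e \cdot a \le 0$. We extend $u$ by $\varphi (x/\abs{x})$ outside $\Bset^3$. The projection on the closed unit ball maps $B_r (a)$ into itself, so that the extension has energy at most $r \sigma$ in $B_r (a) \setminus \Bset^3$.

We use rescaled coordinates $x = (y, z) \in \Rset^2 \times \Rset$ in which $B_r (a)$ becomes $B_{20}$ and $e$ is the direction of the $z$-axis. By \eqref{eq_sigma}, \eqref{eq_force}, \eqref{eq_monotonicity} and \eqref{eq_theta_vartheta}, the extended map satisfies
\begin{gather}
\label{eq_invariance}
 \int_{B_{20}} \abs{\partial_z u}^2 + \abs{Du [x]}^2 \le C \sigma,
 \qquad
 \Bigl\lvert \int_{B_{20}} T : DX \Bigr\rvert \le C \sigma \norm{DX}_{L^\infty},\\
\label{eq_ball_energy}
 \Bigl\lvert \frac{1}{R} \int_{B_R} \abs{Du}^2 - \vartheta \Bigr\rvert \le C \sigma \qquad \text{for } 1 \le R \le 20,
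\end{gather}
for every Lipschitz field $X$ supported in $B_{20}$.

\emph{Step 2. Concentration on the axis.}
Let $s \defeq \abs{y}$, and let $u_s$, $u_\alpha$ and $u_z$ be the derivatives of $u$ along the radial, angular and vertical unit vectors. Since $s u_s = Du [x] - z u_z$, we have $\int_{B_{20}} s^2 \abs{u_s}^2 \le C \sigma$. For $X = \psi (z) \zeta (s) (y, 0)$, one computes
\[
 T : DX = \psi \, s \zeta' \bigl(\abs{u_\alpha}^2 + \abs{u_z}^2 - \abs{u_s}^2\bigr) + 2 \psi \zeta \abs{u_z}^2 - 2 \psi' \zeta \, s u_s \cdot u_z.
\]
We take $\zeta (s) = (4 - s^2)_+$ and $\psi \ge 0$ supported in $[-7, 7]$ and equal to $1$ on $[-6, 6]$. Then \eqref{eq_invariance} gives
\begin{equation}
\label{eq_off_axis}
 \int_{B^2_2 \times (-6, 6)} \abs{y}^2 \abs{Du}^2 \le C \sigma.
\end{equation}
Next we fix a smooth function $\zeta$ with values in $[0, 1]$ such that $\zeta (s) = 1$ for $s \le 1$ and $\zeta (s) = 0$ for $s \ge 2$, and we set $I (z) \defeq \int_{B^2_2} \zeta \abs{Du (y, z)}^2 \dif y$. For $X = (0, \psi (z) \zeta (s))$ we have
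\[
 T : DX = \psi' \zeta \bigl(\abs{Du}^2 - 2 \abs{u_z}^2\bigr) - 2 \psi \zeta' u_s \cdot u_z,
\]
and thus $\abs{\int I \psi'} \le C \sigma \norm{\psi'}_{L^\infty}$ for every Lipschitz function $\psi$ supported in $[-6, 6]$. By duality, the mean value $\bar I$ of $I$ on $(-6, 6)$ satisfies $\int_{-6}^6 \abs{I - \bar I} \le C \sigma$. In view of \eqref{eq_off_axis}, the energies $I_s (z) \defeq \int_{B^2_s} \abs{Du (y, z)}^2 \dif y$ of the slices then satisfy
\begin{equation}
\label{eq_slices}
 \int_{-6}^6 \abs{I_s - \bar I} \le \frac{C \sigma}{s^2} \qquad \text{for } 0 < s \le 1.
\end{equation}
By \eqref{eq_ball_energy} we have $\bar I \le C (\vartheta + \sigma)$. Since $B^2_\varrho \times (\varrho - 1, 1 - \varrho) \subset B_1 \subset B^2_1 \times (-1, 1)$, it follows from \eqref{eq_ball_energy} and \eqref{eq_slices} that
\begin{equation}
\label{eq_vartheta_I}
 \abs{\vartheta - 2 \bar I} \le C (\varrho \vartheta + \sigma/\varrho^2).
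\end{equation}

\emph{Step 3. Choice of the loop.}
Let $\gamma_{s, z} (\alpha) \defeq u (s \cos \alpha, s \sin \alpha, z)$. By \eqref{eq_off_axis} and Fubini's theorem, we can choose $s_0 \in (1, 2)$, $s_1 \in (\varrho, 2 \varrho)$ and $z_0 \in (5, 6)$ in such a way that the restrictions of $u$ below are Sobolev maps with compatible traces, that $\gamma \defeq \gamma_{s_0, z_0}$ has energy at most $C \sigma$, and that
\begin{equation}
\label{eq_surfaces}
 \int_{(B^2_2 \setminus B^2_\varrho) \times \{z_0\}} \abs{Du}^2 + \int_{\partial B^2_{s_1} \times (-6, 6)} \abs{Du}^2 \le \frac{C \sigma}{\varrho^3}.
\end{equation}
For $z \in (0, 4)$, we define a homotopy $H_z : \Sset^1 \times (0, 2) \to \cN$ from $\gamma$ to $\gamma_{s_1, z}$ by letting first the radius go affinely from $s_0$ to $s_1$ at the height $z_0$, and then the height go affinely from $z_0$ to $z$ at the radius $s_1$. Since $\frac{1}{2} \le s_0 - s_1 \le 2$ and $1 \le z_0 - z \le 6$, we deduce from \eqref{eq_surfaces} that
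\begin{equation}
\label{eq_homotopy}
 \int_{\Sset^1 \times (0, 2)} \abs{D H_z}^2 + \abs{\partial_z H_z}^2 \le \frac{C \sigma}{\varrho^4}.
\end{equation}
By \eqref{eq_gluing}, we have $\cF (\gamma) \le I_{s_1} (z) + C \sigma/\varrho^4$ for almost every $z \in (0, 4)$, and thus by \eqref{eq_slices}
\begin{equation}
\label{eq_F_upper}
 \cF (\gamma) \le \bar I + C \sigma/\varrho^4.
\end{equation}

\emph{Step 4. Comparison.}
We choose $z_1 \in (0, 1)$ and $z_2 \in (3, 4)$ with $I_{s_1} (z_i) \le C (\vartheta + \sigma)$, and we set $Q \defeq B^2_{s_1} \times (z_1, z_2)$. We define a map $w$ that equals $u$ outside $Q$ as follows. For $z_1 + \varrho \le z \le z_2 - \varrho$, the slice $w (\cdot, z)$ is obtained by gluing $H_z$ to a fixed optimal filling of $\gamma$. By \eqref{eq_homotopy}, the integral of $\abs{Dw}^2$ on such a slice is at most $\cF (\gamma) + C \sigma/\varrho^4$. In the two remaining cylinders, whose radius and height are comparable to $\varrho$, the map $w$ is the $0$-homogeneous extension of its boundary values from the centre. Its energy there is at most $C \varrho$ times that of the boundary values, which is at most $C (\vartheta + \sigma/\varrho^4)$ by \eqref{eq_surfaces} and \eqref{eq_F_upper}. Hence
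\begin{equation}
\label{eq_competitor}
 \int_Q \abs{Dw}^2 \le (z_2 - z_1) \cF (\gamma) + C (\varrho \vartheta + \sigma/\varrho^4).
\end{equation}

The cylinder $Q$ may leave the domain, but only slightly. In the original coordinates we have $Q \subset B_{r/4} (a)$ and, since $e \cdot a \le 0$ and $r \le \varrho$, we have $\abs{x} < 1 + \varrho r$ on $Q$. Let $\chi \in C^\infty_c (B_r (a), [0, 1])$ be equal to $1$ on $B_{r/2} (a)$, with $\abs{D \chi} \le 4/r$, and let $\Phi (x) \defeq (1 + \varrho r \chi (x)) x$. We have $\abs{D \Phi - \operatorname{id}} \le C \varrho$. If $\varrho_0$ is small enough, then $\Phi$ is a diffeomorphism of $B_r (a)$, and $\Phi (x) \notin Q$ whenever $\abs{x} \ge 1$. Therefore $w \circ \Phi = u \circ \Phi = u$ outside $\Bset^3$, and by minimality
\[
 \int_{B_r (a)} \abs{Du}^2 \le \int_{B_r (a)} \abs{D (w \circ \Phi)}^2 \le (1 + C \varrho) \int_{B_r (a)} \abs{Dw}^2.
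\]
In the rescaled coordinates this yields, by \eqref{eq_ball_energy},
\[
 \int_Q \abs{Du}^2 \le \int_Q \abs{Dw}^2 + C \varrho (\vartheta + \sigma).
\]
Together with \eqref{eq_slices} and \eqref{eq_competitor}, we get $\bar I \le \cF (\gamma) + C (\varrho \vartheta + \sigma/\varrho^4)$. The conclusion follows from this inequality, \eqref{eq_F_upper} and \eqref{eq_vartheta_I}.
\end{proof}

Propositions~\ref{proposition_values} and~\ref{proposition_density} together bound from below the defect of invariance around a singular point.

\begin{lemma}
\label{lemma_gap}
There exist a constant $\eta_0 > 0$, depending only on $\cN$, and a $1$-Lipschitz function $\eta : [0, \infty) \to [\eta_0, \infty)$ such that
\begin{equation}
\label{eq_eta_integral}
 \int_0^{9E} \frac{\dd t}{\eta (t)} \le \frac{C E}{(\ln E)^2}
\end{equation}
and such that if
\begin{equation}
\label{eq_admissible}
 b \in \sing u, \qquad 0 < r \le 1/E \qquad \text{and} \qquad \mu (B_r (b)) \le \eta_0,
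\end{equation}
then for every $e \in \Sset^2$,
\begin{equation}
\label{eq_gap}
 P (b, r) + \frac{1}{r} \int_{B_r (b) \cap \Bset^3} \abs{Du [e]}^2 \ge \eta (\vartheta (b, r)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be given by \eqref{eq_sigma} at the point $b$. We first apply Proposition~\ref{proposition_density} with a fixed $\varrho$, so small that the term $C \varrho \vartheta (b, r)$ can be absorbed. If $\sigma$ is small, then \eqref{eq_epsilon} and \eqref{eq_small_loop} give $\varepsilon_0 \le \vartheta (b, r) \le C \sigma$. Hence $\sigma > 2 \eta_0$ for some constant $\eta_0 > 0$.

We now let $\eta_1 \defeq c (\ln E)^2 \ge \eta_0$ and we apply Proposition~\ref{proposition_density} with $\varrho = E^{-1/5}$. If $\sigma \le 2 \eta_1$, then the loop $\gamma$ has energy at most $R^2 \defeq C \eta_1$. We fix $c$ so small that $\# V_R \le E^{1/10}$ in Proposition~\ref{proposition_values}. Since $\vartheta (b, r) \le 9E$, the number $\vartheta (b, r)$ then lies in the set
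\[
 \mathcal{E} \defeq \bigl\{t \ge 0 \;\big\vert\; \dist (t, 2 V_R) \le C E^{4/5} (\ln E)^2\bigr\}.
\]
It follows that \eqref{eq_gap} holds with $\eta (t) \defeq \min \{\eta_1, \eta_0 + \dist (t, \mathcal{E})\}$. The set where $\eta < \eta_1$ has measure at most $C E^{9/10} (\ln E)^2$, which implies \eqref{eq_eta_integral}.
\end{proof}

\subsection{Counting the singular points}
We say that $(b, r)$ is \emph{admissible} when \eqref{eq_admissible} holds, and we define $\Psi (t) \defeq \int_0^t 1/\eta$. Since $\eta$ is $1$-Lipschitz, for all $t, t' \ge 0$ we have
\begin{equation}
\label{eq_Psi}
 \eta (t') \le \eta (t) \, e^{\abs{\Psi (t') - \Psi (t)}} \qquad \text{and} \qquad \abs{t' - t} \le \eta (t) \bigl(e^{\abs{\Psi (t') - \Psi (t)}} - 1\bigr).
\end{equation}

\begin{proposition}
\label{proposition_counting}
There exist constants $K, C_0 \in (0, \infty)$ such that if $F \subset \sing u$ is finite and if for every $b \in F$ the pair $(b, r)$ is admissible and $\vartheta (b, r) \le t$, then the following hold.
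\begin{enumerate}
\item[(i)] If $\diam F \le r/4$, then $\# F \le e^{K \Psi (t)}$.
\item[(ii)] If $a \in \Rset^3$ and $\dist (a, F) \ge r/16$, then
\[
 \# F \le \frac{C_0 \, e^{K \Psi (t)}}{\eta (t) \, r^3} \int_{(F + B_{r/4}) \cap \Bset^3} \abs{Du (x) [x - a]}^2 \dif x.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to consider the subsets $F$ of a fixed finite subset of $\sing u$. Then (i) is trivial when $r$ is small. We assume that (i) holds for all radii up to $r/2$, and we prove (ii) and (i) for the radius $r$. The constant $C_0$ will not depend on $K$, provided that $K$ is large.

\emph{Proof of (ii).}
Let $\nu$ be the measure with density $r^{-2} \abs{Du (x) [x - a]}^2$ on $(F + B_{r/4}) \cap \Bset^3$. Let $b \in F$, let $s \le r/4$ and let $e \defeq (b - a)/\abs{b - a}$. Since $\abs{b - a} Du [e] = Du [x - a] - Du [x - b]$ and $\abs{b - a} \ge r/16$, it follows from \eqref{eq_gap} and \eqref{eq_pinching} that
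\[
 \eta (\vartheta (b, s)) \le C \, \frac{\nu (B_s (b))}{s} + C \bigl(\vartheta (b, 2s) - \vartheta (b, s)\bigr).
\]
By \eqref{eq_Psi}, there is thus a constant $c_1 > 0$ such that
\begin{equation}
\label{eq_alternative}
 \text{either} \quad \Psi (\vartheta (b, 2s)) - \Psi (\vartheta (b, s)) \ge c_1 \quad \text{or} \quad \nu (B_s (b)) \ge c_1 s \, \eta (\vartheta (b, s)).
\end{equation}
Since $\Psi \ge 0$, there is a smallest integer $j \ge 2$ for which the second inequality holds with $s = 2^{-j} r$. For this radius, we let $n \in \Nset$ be the integer part of $\Psi (t) - \Psi (\vartheta (b, s))$. The first inequality in \eqref{eq_alternative} holds at the previous radii, so that $c_1 (j - 2) < n + 1$.

Let $F_{j, n}$ be the set of the points of $F$ that correspond to given values of $j$ and $n$. By \eqref{eq_Psi}, each of them satisfies $\nu (B_s (b)) \ge c_1 s \, \eta (t) e^{-n - 1}$. Considering a maximal $2s$-separated subset, we split $F_{j, n}$ into at most $C \, 2^j e^n \nu (\Rset^3)/(r \eta (t))$ sets of diameter at most $s/4$. By (i), each of these has at most $e^{K (\Psi (t) - n)}$ elements. Summing over $j$ and $n$, we get
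\[
 \# F \le C \, e^{K \Psi (t)} \frac{\nu (\Rset^3)}{r \, \eta (t)} \sum_{n \in \Nset} 2^{n/c_1} e^{(1 - K) n},
\]
and the series is bounded by $2$ when $K \ge 2 + 1/c_1$. This proves (ii); we can assume that $C_0 \ge 1$.

\emph{Proof of (i).}
Let $a \in F$ maximize $\vartheta (\cdot, r/2)$ on $F$, and let
\[
 \Delta \defeq \Psi (t) - \Psi (\vartheta (a, r/2)) \ge 0 \qquad \text{and} \qquad \Delta_0 \defeq \frac{1}{4 C_0}.
\]
By the induction assumption, any subset of $F$ of diameter at most $r/8$ has at most $e^{K (\Psi (t) - \Delta)}$ elements. The set $F$ is the union of at most $C$ such subsets, and so (i) holds when $\Delta \ge \Delta_0$, provided that $e^{K \Delta_0} \ge C$.

If $\Delta < \Delta_0$, then by \eqref{eq_pinching} and \eqref{eq_Psi}
\[
 P (a, r/2) \le t - \vartheta (a, r/2) \le 2 \Delta \, \eta (t).
\]
We apply the induction assumption to $F \cap B_{r/16} (a)$ and (ii) to $F \setminus B_{r/16} (a)$. Since $F + B_{r/4} \subset B_{r/2} (a)$, we get
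\[
 \# F \le e^{K \Psi (t)} \bigl(e^{-K \Delta} + 2 C_0 \Delta\bigr).
\]
The last factor is a convex function of $\Delta$. It equals $1$ at $0$, and it is at most $1$ at $\Delta_0$ provided that $e^{K \Delta_0} \ge 2$. Hence (i) also holds in this case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_upper}]
Let $S \subset \sing u$ be finite. For $b \in S$, let $r_b > 0$ be the largest radius for which $(b, r_b)$ is admissible. Then either $r_b = 1/E$ or $\mu (\bar B_{r_b} (b)) \ge \eta_0$. Going through the balls $\bar B_{r_b} (b)$ by increasing radii, we keep those that do not meet a ball that was kept before. The set $A$ of the centres of these disjoint balls satisfies $\# A \le C E^3$, and for every $b \in S$ there is a point $a (b) \in A$ such that $\abs{b - a (b)} \le 2 r_b$.

For $a \in A$ and $r \in 2^{\Zset}$, we apply Proposition~\ref{proposition_counting} (ii) with $t = 9E$ to the set
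\[
 F \defeq \{b \in S \mid a (b) = a \text{ and } 2r < \abs{b - a} \le 4r\}.
\]
This is possible since $r < r_b$ for every $b \in F$, and it gives
\[
 \# F \le C e^{K \Psi (9E)} \int_{B_{5r} (a) \setminus B_r (a)} q_a.
\]
Summing over $r$ and $a$, we deduce from \eqref{eq_global} that $\# S \le C E^4 e^{K \Psi (9E)}$. The estimate \eqref{eq_upper} then follows from \eqref{eq_eta_integral}.
\end{proof}

\section{Minimal discs with large liftings}

We now turn to Theorem~\ref{theorem_lower}. From now on, $k$ is a large integer, $\Lambda \defeq k \ln k$, and the constants $C$ and $c$ do not depend on $k$. We write $\cA (v)$ for the area of a Lipschitz map $v$ on a planar domain, counted with multiplicity, so that $2 \cA (v) \le \int \abs{Dv}^2$.

\subsection{Two slowly diverging circles}
Let $\mathcal{K}$ be a compact connected Riemannian manifold of dimension $4$, without boundary, whose fundamental group is the Baumslag--Solitar group
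\[
 \langle \mathsf{a}, \mathsf{b} \mid \mathsf{b} \mathsf{a} \mathsf{b}^{-1} = \mathsf{a}^2 \rangle.
\]
The element $\mathsf{a}$ has infinite order, and we represent it by an embedded loop $\mathsf{a} : \Rset/\Zset \to \mathcal{K}$. In the product $\cM \defeq \mathcal{K} \times \Rset/\Zset$, whose last coordinate is denoted by $s$, we consider the embedded loops $\mathsf{g}_1 (s) \defeq (\mathsf{a} (0), s)$ and $\mathsf{g}_2 (s) \defeq (\mathsf{a} (s), s)$, based at $o \defeq (\mathsf{a} (0), 0)$. In $\pi_1 (\cM, o)$, the class $\mathsf{g}_1$ is central and $\mathsf{g}_2 = \mathsf{a} \mathsf{g}_1$.

Let $U_i$ be an open tubular neighbourhood of $\mathsf{g}_i$. We fix a point $\lifting{o}$ above $o$ in the universal covering $\lifting{\cM}$, we let $\lifting{U}_i$ be the component of the preimage of $U_i$ that contains $\lifting{o}$, and we lift $s$ to a real function with $s (\lifting{o}) = 0$.

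\begin{lemma}
\label{lemma_triangle}
The set $\lifting{U}_1 \cap \lifting{U}_2$ is bounded. Moreover, there exists a Lipschitz map $\Delta : [0, 1]^2 \to \cM$ with $\cA (\Delta) \le C \Lambda$ such that $\Delta (0, \cdot)$ runs $k$ times through $\mathsf{g}_1$ starting from $o$, $\Delta (\cdot, 0)$ runs $k$ times through $\mathsf{g}_2$ starting from $o$, and the two other sides are mapped into $\mathcal{K} \times \{0\}$.
\end{lemma}

\begin{proof}
The set $\lifting{U}_i$ stays at a bounded distance from the orbit of $\lifting{o}$ under the powers of $\mathsf{g}_i$. A point of $\lifting{U}_1 \cap \lifting{U}_2$ thus gives integers $i$ and $j$ for which $\mathsf{g}_1^{-i} \mathsf{g}_2^j = \mathsf{a}^j \mathsf{g}_1^{j - i}$ belongs to a fixed finite set. Since $\mathsf{a}$ has infinite order, $i$ and $j$ are bounded.

We define words representing $\mathsf{a}^j$ by letting $\mathsf{w}_0$ be empty, $\mathsf{w}_{2j + 1} \defeq \mathsf{w}_{2j} \mathsf{a}$ for $j \ge 0$, and $\mathsf{w}_{2j} \defeq \mathsf{b} \mathsf{w}_j \mathsf{b}^{-1}$ for $j \ge 1$. The length of $\mathsf{w}_j$ is at most $C \ln (j + 2)$. One use of the relation turns $\mathsf{w}_{2j + 1} \mathsf{a}$ into $\mathsf{b} \mathsf{w}_j \mathsf{a} \mathsf{b}^{-1}$, so that by induction $C \ln (j + 2)$ uses turn $\mathsf{w}_j \mathsf{a}$ into $\mathsf{w}_{j + 1}$. With the relations $\mathsf{g}_2 = \mathsf{a} \mathsf{g}_1$, $\mathsf{a} \mathsf{g}_1 = \mathsf{g}_1 \mathsf{a}$ and $\mathsf{b} \mathsf{g}_1 = \mathsf{g}_1 \mathsf{b}$, the word $\mathsf{w}_j \mathsf{g}_2$ is then turned into $\mathsf{g}_1 \mathsf{w}_{j + 1}$ in $C \ln (j + 2)$ steps. Hence $\mathsf{g}_2^k$ is turned into $\mathsf{g}_1^k \mathsf{w}_k$ in $C k \ln k$ steps. Each step is realized by one of finitely many Lipschitz homotopies, and free reductions cost no area.
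\end{proof}

\subsection{Reflection across the circles}
We fix functions $\alpha_i \in C^\infty (\cM, [0, 1])$ such that $\alpha_i = 0$ on $\mathsf{g}_i$ and $\alpha_i = 1$ outside $U_i$. We also fix an even function $\chi \in C^\infty (\Rset, [0, \infty))$ that vanishes on $[-2, 2]$, tends to infinity at infinity and satisfies $\chi (3) = 2$. By Sard's theorem, we can choose a point $n^* = (n^*_1, n^*_2, n^*_3) \in \Sset^2$ with $n^*_3 \ne 0$ such that the equations
\begin{equation}
\label{eq_B}
 \chi (t_i) + n_i - \chi (2 + \alpha_i (p)) = n^*_i \qquad (i \in \{1, 2\})
\end{equation}
define a smooth compact submanifold of points $(p, n, t) \in \cM \times \Sset^2 \times \Rset^2$. We let $\cB$ be its connected component through $b_0 \defeq (o, n^*, (2, 2))$, endowed with the induced metric. It has dimension $7$, and we will use two of its features:
\begin{itemize}
\item the equations \eqref{eq_B} are not affected when $t_i$ is replaced by $-t_i$ or is moved inside $[-2, 2]$;
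\item if $\abs{t_i} \le 2$, then $\chi (2 + \alpha_i (p)) < 2$ and therefore $p \in U_i$.
\end{itemize}

We still write $t$ for the corresponding function on the universal covering $\lifting{\cB}$. We fix a radial function $\zeta \in C^\infty_c (B^2_{1/2}, [0, 1])$ that is not identically zero.

\begin{proposition}
\label{proposition_discs}
For every $k$ large enough, there exist a primitive $\beta : \lifting{\cB} \to \Rset$ of the form $- \dd s$, smooth functions $\hat t_1, \hat t_2 : \lifting{\cB} \to [0, 1]$ with $\abs{\dd \hat t_i} \le C$, and a map $v \in C^\infty (\overline{\Bset^2}, \lifting{\cB})$ such that, with $\omega \defeq \dd \hat t_1 \wedge \dd \hat t_2$,
\begin{enumerate}
\item[(a)] $\int_{\Bset^2} \abs{Dv}^2 = 2 \cA (v) \le C \Lambda$, and $v$ minimizes the area among the Lipschitz maps that have the same boundary values;
\item[(b)] $\abs{t} < 1/4$ and $\abs{\beta - k} \le C$ on $\supp \omega$;
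\item[(c)] $\abs{\beta \circ v} \le 1$ on $\Sset^1$, and the projection of $v (\Sset^1)$ on $\cB$ meets the ball of radius $1$ around $b_0$;
\item[(d)] $\abs{\beta \circ v - k} \le C$ at every point where $\abs{t \circ v} < 1$;
\item[(e)] the set $\{\abs{\beta \circ v} \ge k/8\}$ has measure at most $C \exp (- c k/\ln k)$;
\item[(f)] $\bigl\lvert \int_{\Bset^2} \zeta \, v^* \omega \bigr\rvert \ge c/\Lambda$.
\end{enumerate}
\end{proposition}

We will use the solution of the Plateau problem by Morrey \cite{Morrey} and its boundary regularity by Heinz \& Hildebrandt \cite{HH}: a smooth contractible Jordan curve in a compact Riemannian manifold bounds a weakly conformal harmonic map, smooth on the closed disc, which parametrizes the curve monotonically and has least area among all the discs that span it.

\begin{proof}[Proof of Proposition~\ref{proposition_discs}]
\emph{Step 1. A disc of small area.}
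With $\Delta$ given by Lemma~\ref{lemma_triangle}, we define $v_0 = (p, n^*, t) : [-3, 3]^2 \to \cB$ by
\[
 p (y) \defeq \Delta \bigl((\abs{y_1} - 2)_+, (\abs{y_2} - 2)_+\bigr),
 \qquad
 t_i (y) \defeq
 \begin{cases}
  y_i & \text{if } \abs{y_i} \le 2,\\
  \sgn (y_i) \bigl(2 + \alpha_i (p (y))\bigr) & \text{otherwise}.
 \end{cases}
\]
When $\abs{y_i} \le 2$ the point $p (y)$ lies on $\mathsf{g}_i$, so that $v_0$ is Lipschitz and satisfies \eqref{eq_B}. It consists of four Lipschitz images of $\Delta$, four strips of area at most $Ck$ and a flat square, and thus $\cA (v_0) \le C \Lambda$. Its boundary passes through $b_0$ and satisfies $\abs{t} \ge 2$.

We lift $v_0$ to $\lifting{\cB}$, keeping its name. We lift the projection $p : \cB \to \cM$ to the map $\lifting{p} : \lifting{\cB} \to \lifting{\cM}$ that sends $v_0 (0)$ to $\lifting{o}$, and we set $\beta \defeq k - s \circ \lifting{p}$. Then $\abs{\dd \beta} \le 1$, and $\beta = 0$ on the boundary of $v_0$. Moreover $\lifting{p} \circ v_0 \in \lifting{U}_i$ wherever $\abs{t_i \circ v_0} < 2$.

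We approximate the boundary loop of $v_0$ uniformly, with bounded Lipschitz constants, by smooth Jordan curves of $\cB$. We fix one of them, which is so close that the geodesic homotopy to it has area at most $1$ and stays in $\{\abs{t} > 1\}$. We let $v$ be the corresponding lifting of a solution of the Plateau problem for this curve. If the approximation is close enough, then (a) and (c) hold, and
\begin{equation}
\label{eq_boundary_walls}
 \lifting{p} (v (y)) \in \lifting{U}_i \qquad \text{whenever } y \in \Sset^1 \text{ and } \abs{t_i (v (y))} \le 1.
\end{equation}
By (a), the map $v$ also minimizes the Dirichlet energy among the Lipschitz maps with the same boundary values.

\emph{Step 2. The form $\omega$.}
Let $W_i$ be the component of $\{\abs{t_i} < 1\} \subset \lifting{\cB}$ that contains $v_0 (0)$. By connectedness, $\lifting{p} (W_i) \subset \lifting{U}_i$. We fix $\phi \in C^\infty (\Rset, [0, 1])$ with $\phi = 0$ on $(-\infty, -\frac{1}{8}]$ and $\phi = 1$ on $[\frac{1}{8}, \infty)$. The $1$-form that equals $\dd (\phi \circ t_i)$ on $W_i$ and vanishes elsewhere is smooth and closed. It has thus a primitive $\hat t_i$ that equals $\phi \circ t_i$ on $W_i$. Since $\lifting{\cB}$ is connected and $\hat t_i$ is locally constant outside the closed set $W_i \cap \{\abs{t_i} \le \frac{1}{8}\}$, the function $\hat t_i$ takes its values in $[0, 1]$. The assertion (b) follows from Lemma~\ref{lemma_triangle}. Only the central square contributes to $\int v_0^* \omega$, which equals $1$. By Stokes' formula, we have then
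\begin{equation}
\label{eq_degree}
 \Bigl\lvert \int_{\Bset^2} v^* \omega \Bigr\rvert = 1.
\end{equation}

\emph{Step 3. Proof of (d).}
Let $G$ be a component of the open set $\{y \in \Bset^2 \mid \abs{t_i (v (y))} < 1\}$. We claim that $\bar G$ meets $\Sset^1$. Otherwise $\abs{t_i \circ v} = 1$ on $\partial G$, and $t_i \circ v$ is not constant in $G$. Let $O$ be the unbounded component of $\Rset^2 \setminus \bar G$. Since $\bar G$ is a planar continuum, the set $\partial O \subset \partial G$ is connected, and $t_i \circ v$ has a constant value $\varsigma \in \{-1, 1\}$ on it. In the projection of $v$ on $\cB$, we replace on $\Rset^2 \setminus O$ the component $t_i$ by $\varsigma \max \{\abs{t_i}, 1\}$. This gives a Lipschitz map into $\cB$ that has the same boundary values and a strictly smaller energy. Its lifting contradicts the minimality of $v$.

Since $\bar G$ is connected and $p \circ v \in U_i$ on $\bar G$, the claim and \eqref{eq_boundary_walls} imply that $\lifting{p} \circ v \in \lifting{U}_i$ on $\bar G$. Hence $\lifting{p} \circ v \in \lifting{U}_1 \cap \lifting{U}_2$ wherever $\abs{t \circ v} < 1$, and (d) follows from Lemma~\ref{lemma_triangle}.

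\emph{Step 4. Proof of (e) and (f).}
The function $g \defeq (\abs{\beta \circ v} - 1)_+$ vanishes on $\Sset^1$ and satisfies $\int_{\Bset^2} \abs{Dg}^2 \le C \Lambda$. The Moser--Trudinger inequality \cite{Moser} gives $\int_{\Bset^2} \exp (c g^2/\Lambda) \le C$, which implies (e).

The previous steps are not affected when $v$ is composed with a conformal automorphism of the disc, and we use this freedom to obtain (f). Let $\mathrm{vol}$ be the hyperbolic area on $\Bset^2$. For $a \in \Bset^2$, let $M_a$ be an automorphism that preserves the orientation and satisfies $M_a (0) = a$, and let $J (a) \defeq \int_{\Bset^2} \zeta \, (v \circ M_a)^* \omega$. Since $\zeta$ is radial, Fubini's theorem and \eqref{eq_degree} give
\begin{equation}
\label{eq_average}
 \Bigl\lvert \int_{\Bset^2} J \dif \mathrm{vol} \Bigr\rvert = \int_{\Bset^2} \zeta \dif \mathrm{vol} > 0.
\end{equation}
If $J (a) \ne 0$, then by (b) we have $\beta \circ v \circ M_a \ge k - C$ at some point of $B^2_{1/2}$. By the small-energy gradient estimate for harmonic maps on surfaces \cite{SaU}, either the energy of $v \circ M_a$ on $B^2_{3/4}$ is at least $c$, or its gradient is bounded by $C$ on $B^2_{1/2}$, in which case $g \circ M_a \ge 1$ there. In both cases
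\[
 \int_{M_a (B^2_{3/4})} \abs{Dv}^2 + \int_{M_a (B^2_{3/4})} g^2 \dif \mathrm{vol} \ge c.
\]
We integrate this inequality with respect to $a$. By Hardy's inequality $\int g^2 \dif \mathrm{vol} \le C \int \abs{Dg}^2$, we get $\mathrm{vol} (\{J \ne 0\}) \le C \Lambda$. In view of \eqref{eq_average}, there is thus a point $a$ with $\abs{J (a)} \ge c/\Lambda$, and we replace $v$ by $v \circ M_a$.
\end{proof}

\section{Minimizers with many singularities}

\subsection{The target manifold}
Let $e^{h_0} \defeq (3 + \sqrt{5})/2$. Diagonalizing the matrix $\bigl(\begin{smallmatrix} 2 & 1\\ 1 & 1 \end{smallmatrix}\bigr)$, we get a lattice $\Gamma \subset \Rset^2$ that is invariant under $(\xi_1, \xi_2) \mapsto (e^{-h_0} \xi_1, e^{h_0} \xi_2)$ and for which the first coordinate axis is dense in $\Rset^2/\Gamma$. Let $\cS$ be the compact quotient of $\Rset^3$, endowed with the metric $\dd h^2 + e^{2h} \dd \xi_1^2 + e^{-2h} \dd \xi_2^2$, by the group generated by the translations of $\Gamma$ in $(\xi_1, \xi_2)$ and by
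\begin{equation}
\label{eq_deck}
 (h, \xi_1, \xi_2) \mapsto (h + h_0, e^{-h_0} \xi_1, e^{h_0} \xi_2).
\end{equation}
Let $G' \subset G \subset \cS$ be two concentric open balls around the image of the origin, with distinct radii that are smaller than the injectivity radius. By the minimality of irrational linear flows on the torus, there is a sequence $0 = \sigma_0 < \sigma_1 < \dotsb$ such that
\begin{equation}
\label{eq_returns}
 1 \le \sigma_{j + 1} - \sigma_j \le C \qquad \text{and} \qquad (0, \sigma_j, 0) \text{ projects into } G'.
\end{equation}

We fix a $2$-periodic function $\psi \in C^\infty (\Rset, [0, 1])$ with $\psi = 0$ on $[-\frac{1}{4}, \frac{1}{4}]$ and $\psi = 1$ on $[\frac{3}{4}, \frac{5}{4}]$. On the manifold
\[
 \cN_0 \defeq \cB \times \Sset^2 \times \Rset/2\Zset \times \cS,
\]
whose points are written $(b, \lambda, \tau, h, \xi_1, \xi_2)$, we consider the Riemannian metric
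\begin{equation}
\label{eq_metric}
 \abs{\dd b}^2 + \abs{\dd \lambda}^2 + (\dd \tau - \lambda_1 \dd \beta)^2 + (\dd h - \lambda_2 \psi' (\tau) \dd \beta)^2 + e^{2h} \dd \xi_1^2 + e^{-2h} \dd \xi_2^2.
\end{equation}
Here $\dd \beta = - \dd s$ is a form on $\cB$ that does not depend on $k$. The variable $\tau$ is a clock driven by $\beta$, and $\lambda$ is a parameter that will be set by the boundary values.

Finally we make a hole in $\cN_0$, so that the region $\{\abs{t} \le \frac{1}{4}\}$ can only be crossed above $G$. Let $F \in C^\infty (\cN_0, \Rset)$ have $0$ as a regular value and satisfy
\begin{align*}
 F &= 1 && \text{if } \abs{t (b)} \ge \tfrac{1}{2} \text{ or } (h, \xi_1, \xi_2) \in G',\\
 F &< 0 && \text{if } \abs{t (b)} \le \tfrac{1}{4} \text{ and } (h, \xi_1, \xi_2) \notin G.
\end{align*}
The target $\cN$ is the component of the hypersurface $\{(q, t_3) \in \cN_0 \times \Rset \mid t_3^2 = F (q)\}$ that contains the points with $b = b_0$ and $t_3 = 1$, endowed with the induced metric. It is a compact manifold without boundary of dimension $13$. The projection $\cN \to \cN_0$ is $1$-Lipschitz, and a map into $\{F = 1\}$ gives a map into the hypersurface with the same energy by setting $t_3 = 1$.

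\subsection{The boundary values}
We take $\beta$, $\omega$ and $v$ from Proposition~\ref{proposition_discs}, and we set $m \defeq \int_{\Bset^2} \abs{Dv}^2$. With the constant $c$ of its assertion (e), we let $L$ be the largest multiple of $h_0$ such that $7 L \le c k/\ln k$, and we set $\delta \defeq e^{-L/2}$. Then
\begin{equation}
\label{eq_core}
 \bigl\lvert \{\abs{\beta \circ v} \ge k/8\} \bigr\rvert \le C \delta^{14},
\end{equation}
and $\delta$ decays faster than every power of $\Lambda$ as $k \to \infty$. We choose $\lambda^* \in \Sset^2$ with $\lambda_1^* = 1/k$ and $\lambda_2^* = L/k$.

We work on the cylinder $Z \defeq \Bset^2 \times (0, 1)$, with coordinates $(y, z)$. Maps into $\cN_0$ are described by their liftings to $\lifting{\cN}_0 = \lifting{\cB} \times \Sset^2 \times \Rset \times \Rset^3$.

\begin{lemma}
\label{lemma_competitor}
There exists a map $u_0 \in W^{1, 2} (Z, \cN)$ such that
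\begin{equation}
\label{eq_energy_u0}
 \int_Z \abs{D u_0}^2 \le m + \pi \delta^2 + C \Lambda \delta^4
\end{equation}
and whose projection on $\cN_0$ has a lifting that satisfies
\begin{equation}
\label{eq_u0}
 \lambda = \lambda^*, \qquad \tau = \beta (b)/k, \qquad h = L \psi (\beta (b)/k), \qquad \abs{\xi_1 - \delta z} \le C \delta^2, \qquad \xi_2 = 0.
\end{equation}
Moreover, $b (y, z) = v (y)$ near the bottom of $Z$. Near the lateral boundary, the map $u_0$ is smooth, $b (y, z) = v (y)$ and $\xi_1 = \delta z$.
\end{lemma}

\begin{proof}
Let $z_j \defeq \delta \sigma_j$ and $J_j \defeq (z_{j + 1} - \delta^5, z_{j + 1})$. We define a continuous staircase $S$ by letting $S = \delta^2 \sigma_j$ on $[z_j, z_{j + 1} - \delta^5]$ and $S$ be affine on each $J_j$. By \eqref{eq_returns}, we have $\abs{S (z) - \delta z} \le C \delta^2$ and $\abs{S'} \le C \delta^{-3}$, and the set $J \defeq (0, 1) \cap \bigcup_j J_j$ has measure at most $2 \delta^4$.

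We fix $\chi_0 \in C^\infty (\Rset, [0, 1])$ with $\chi_0 = 0$ on $(-\infty, \frac{1}{8}]$ and $\chi_0 = 1$ on $[\frac{1}{4}, \infty)$. We first define a Lipschitz map into $\lifting{\cN}_0$ by taking
\[
 b (y, z) \defeq v (y), \qquad \xi_1 (y, z) \defeq \delta z + \chi_0 \bigl(\beta (v (y))/k\bigr) \bigl(S (z) - \delta z\bigr),
\]
and the other components as in \eqref{eq_u0}. Only the first and fifth terms of \eqref{eq_metric} contribute to its energy, which is thus $m + \int_Z e^{2h} \abs{D \xi_1}^2$. Since $h = 0$ wherever $D_y \xi_1 \ne 0$, we have $\int_Z e^{2h} \abs{D_y \xi_1}^2 \le C \Lambda \delta^4$. Where $\abs{\beta \circ v} < k/8$ we have $e^h \partial_z \xi_1 = \delta$, and elsewhere $e^{2h} \abs{\partial_z \xi_1}^2 \le C \delta^{-10}$. By \eqref{eq_core}, this map satisfies \eqref{eq_energy_u0}.

It remains to push it into $\{F = 1\}$, which is only needed where $\abs{t \circ v} < \frac{1}{2}$. There, Proposition~\ref{proposition_discs} (d) gives $h = L$ and $\xi_1 = S (z)$. By \eqref{eq_deck}, the point $(L, S (z), 0)$ has the same image in $\cS$ as $(0, e^L S (z), 0)$. If $z \notin J$, this image lies in $G'$ by \eqref{eq_returns}.

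If $z \in J_j$, then the point $(t, e^L \xi_1)$ lies in the cylinder $Q_j \defeq \bar B^2_{1/2} \times [\sigma_j, \sigma_{j + 1}] \subset \Rset^3$. We replace it by its radial projection on $\partial Q_j$ from a point $a_j$, and we leave the other coordinates unchanged. This preserves \eqref{eq_B} and \eqref{eq_u0}, it does not move the points of $\partial Q_j$, and it gives values in $\{F = 1\}$. The metric is Euclidean in the three variables $(t, e^L \xi_1)$, and the derivative of the projection is bounded by $C/\abs{\,\cdot - a_j}$, which is locally square integrable in $\Rset^3$. By averaging over $a_j$ in a ball of radius $\frac{1}{4}$ around the centre of $Q_j$, as in \cite{HKL,HL}, we can choose these points so that the new map belongs to $W^{1, 2}$ and that the energy increases by at most
\[
 C \int_{\{\abs{t \circ v} < 1/2\} \times J} \bigl(\abs{Dv}^2 + e^{2L} \abs{S'}^2\bigr) \le C \Lambda \delta^4.
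\]
Here we have used \eqref{eq_core} again. We conclude by setting $t_3 = 1$. By Proposition~\ref{proposition_discs} (c), the resulting map takes its values in the component $\cN$.
\end{proof}

\subsection{Estimates on the minimizer}
Let $u \in W^{1, 2} (Z, \cN)$ be a minimizing harmonic map with the same trace as $u_0$. It is smooth near the lateral boundary $\Sset^1 \times (0, 1)$. Hence, for all $z$ outside a locally finite subset of $(0, 1)$, the slice $u (\cdot, z)$ is smooth on $\overline{\Bset^2}$.

Since $Z$ is convex, the projection of $u$ on $\cN_0$ has a lifting in $W^{1, 2} (Z, \lifting{\cN}_0)$ \cite[th.\ 1]{BC}. Two liftings of class $W^{1/2, 2}$ of the same map on the connected set $\partial Z$ differ by a deck transformation (see \cite[lem.\ A.4]{BC} and \cite[prop.\ 1.3]{VS}). We can thus choose the lifting with the same trace as that of Lemma~\ref{lemma_competitor}. From now on $(b, \lambda, \tau, h, \xi_1, \xi_2)$ denotes this lifting, $\beta$ stands for $\beta \circ b$, and $b_z \defeq b (\cdot, z)$.

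By Proposition~\ref{proposition_discs} (a), the excess $\epsilon (z) \defeq \int_{\Bset^2} \abs{D b_z}^2 - m$ is nonnegative for almost every $z$. Setting
\[
 V^2 \defeq \abs{D \lambda}^2 + \abs{D \tau - \lambda_1 D \beta}^2 + \abs{Dh - \lambda_2 \psi' (\tau) D \beta}^2,
\]
we deduce from the minimality of $u$, from \eqref{eq_metric} and from \eqref{eq_energy_u0} that
\begin{equation}
\label{eq_excess}
 \int_0^1 \epsilon + \int_Z \bigl(\abs{\partial_z b}^2 + V^2 + e^{2h} \abs{D \xi_1}^2\bigr) \le \pi \delta^2 + C \Lambda \delta^4.
\end{equation}

In order to single out the region where the first three identities of \eqref{eq_u0} almost hold, we let $\kappa \defeq \delta^{1/4}$, we fix $\chi_1 \in C^\infty_c ((-1, 1), [0, 1])$ equal to $1$ near $0$, and we define
\[
 \Xi \defeq \chi_1 \Bigl(\frac{\abs{\lambda - \lambda^*}}{\kappa^3}\Bigr) \, \chi_1 \Bigl(\frac{\tau - \beta/k}{\kappa^2}\Bigr) \, \chi_1 \Bigl(\frac{h - L \psi (\beta/k)}{\kappa}\Bigr).
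\]
Writing $[\xi]$ for the truncation of $\xi \in \Rset$ to the interval $[-2 \delta, 2 \delta]$, we also set
\[
 w \defeq \min \{2 \Xi, 1\} \, [\xi_1].
\]

\begin{lemma}
\label{lemma_linear}
One has
\[
 \norm{D \Xi}_{L^2 (Z)} \le C \kappa \Lambda^{1/2} \qquad \text{and} \qquad \int_Z \abs{D (w - \delta z)}^2 \le C \kappa \Lambda^{1/2} \delta^2.
\]
\end{lemma}

\begin{proof}
On the set $\{\Xi \ne 0\}$, the choice of $\lambda^*$ gives
\[
 \abs{D (\tau - \beta/k)} \le V + \kappa^3 \abs{Db} \qquad \text{and} \qquad \abs{D (h - L \psi (\beta/k))} \le V + C \kappa^2 \abs{Db}.
\]
Therefore $\abs{D \Xi} \le C (\kappa^{-3} V + \kappa \abs{Db})$. The first estimate follows, since $\norm{V}_{L^2} \le C \delta = C \kappa^4$ by \eqref{eq_excess} and $\norm{Db}_{L^2}^2 \le C \Lambda$.

Since $\psi \ge 0$, we have $h \ge - \kappa$ on $\{\Xi \ne 0\}$. Hence, by \eqref{eq_excess},
\[
 \norm{Dw}_{L^2} \le e^{\kappa} \norm{e^h D \xi_1}_{L^2} + 4 \delta \norm{D \Xi}_{L^2} \le \sqrt{\pi} \, \delta \, (1 + C \kappa \Lambda^{1/2}).
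\]
On $\partial Z$ we have $\Xi = 1$ and $\abs{w - \delta z} \le C \delta^2$, so that $\int_Z \partial_z w \ge \pi \delta - C \delta^2$. We obtain the second estimate by expanding the square.
\end{proof}

The minimality of the area of $v$ prevents the slices from hiding a bubble in the region where $\Xi$ is small.

\begin{lemma}
\label{lemma_bubbles}
One has
\[
 \int_0^1 \cA \bigl(b_z \vert_{\{\Xi (\cdot, z) < 1/2\}}\bigr) \dif z \le C \kappa \Lambda^2.
\]
\end{lemma}

\begin{proof}
We consider a smooth slice and we set $\ell (z) \defeq \int_{\Bset^2} \abs{D_y \Xi}\, \abs{D b_z}$. We claim that
\begin{equation}
\label{eq_bubble}
 \cA \bigl(b_z \vert_{\{\Xi (\cdot, z) < 1/2\}}\bigr) \le \epsilon (z) + C \Lambda \, \ell (z).
\end{equation}
Since $2 \cA (b_z) \le m + \epsilon (z)$, we can assume that $\ell (z)$ is smaller than a fixed constant. By the coarea formula and Sard's theorem, the function $\Xi (\cdot, z)$ has a regular value in $(\frac{1}{2}, 1)$ whose level set is mapped by $b_z$ onto curves of total length at most $2 \ell (z)$. As $\Xi = 1$ on $\Sset^1$, this level set consists of finitely many disjoint Jordan curves, and the discs enclosed by the outermost ones cover $\{\Xi (\cdot, z) < \frac{1}{2}\}$. On each of these discs we replace $b_z$ by a cone over its boundary values in normal coordinates. The cones have a total area of at most $C \ell (z)^2$. By Proposition~\ref{proposition_discs} (a),
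\[
 \frac{m}{2} = \cA (v) \le \frac{m + \epsilon (z)}{2} - \cA \bigl(b_z \vert_{\{\Xi (\cdot, z) < 1/2\}}\bigr) + C \ell (z)^2,
\]
which proves \eqref{eq_bubble}. We conclude by integration, since $\int_0^1 \epsilon \le C \delta^2$ by \eqref{eq_excess} and $\int_0^1 \ell \le C \kappa \Lambda$ by Lemma~\ref{lemma_linear}.
\end{proof}

\subsection{Counting the jumps}
The preimage of $G$ in $\Rset^3$ is a disjoint union of balls. At a point of $Z \setminus \sing u$ where $\abs{t (b)} < \frac{1}{4}$, the point $(h, \xi_1, \xi_2)$ lies in one of these balls, because $F \ge 0$ on $\cN$. We let $\bar w$ be the truncation to $[-2 \delta, 2 \delta]$ of the coordinate $\xi_1$ of the centre of that ball. The function $\bar w$ is locally constant. By Proposition~\ref{proposition_discs} (b), the form $\bar w \, b^* \omega$, extended by zero, is therefore smooth and closed on $Z \setminus \sing u$.

We will show that the function
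\[
 X (z) \defeq \int_{\Bset^2} \zeta \, \bar w \, b_z^* \omega
\]
is almost linear, although it can only vary significantly at the heights of singular points.

\begin{proposition}
\label{proposition_jumps}
If $k$ is large enough, then $u$ has at least $\delta^{-1/9}$ singular points in $B^2_{1/2} \times [\frac{1}{3}, \frac{2}{3}]$.
\end{proposition}

\begin{proof}
Let $Y (z) \defeq \int_{\Bset^2} \zeta \, b_z^* \omega$ and $Y_0 \defeq \int_{\Bset^2} \zeta \, v^* \omega$. The form $b^* \omega = \dd (\hat t_1 \circ b) \wedge \dd (\hat t_2 \circ b)$ is the Jacobian of a map in $W^{1, 2} (Z, \Rset^2)$. It is thus closed in the sense of distributions, and it remains so when $b$ is extended by $v$ to $z < 0$. Hence, for almost every $z \in (0, 1)$, by \eqref{eq_excess},
\begin{equation}
\label{eq_Y}
 \abs{Y (z) - Y_0} \le C \int_Z \abs{\partial_z b} \, \abs{D_y b} \le C \Lambda^{1/2} \delta.
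\end{equation}
In the same way, if $I \subset (0, 1)$ is an open interval such that $B^2_{1/2} \times I$ contains no singular point, then Stokes' formula for the closed form $\bar w \, b^* \omega$ and the bound $\abs{\bar w} \le 2 \delta$ give
\begin{equation}
\label{eq_X_constant}
 \abs{X (z) - X (z')} \le C \Lambda^{1/2} \delta^2 \qquad \text{for almost every } z, z' \in I.
\end{equation}

We now decompose
\begin{equation}
\label{eq_decomposition}
 X (z) - \delta z Y_0 = \int_{\Bset^2} \zeta (\bar w - w) \, b_z^* \omega + \int_{\Bset^2} \zeta (w - \delta z) \, b_z^* \omega + \delta z \, (Y (z) - Y_0).
\end{equation}
At a point where $b^* \omega \ne 0$ and $\Xi \ge \frac{1}{2}$, we have $w = [\xi_1]$ and, by Proposition~\ref{proposition_discs} (b), $h \ge L - \kappa$. On the corresponding ball above $G$, the coordinate $\xi_1$ thus oscillates by at most $C e^{-L}$, and so $\abs{\bar w - w} \le C \delta^2$. Where $\Xi < \frac{1}{2}$, we use the bound $\abs{\bar w - w} \le 4 \delta$ and Lemma~\ref{lemma_bubbles}. The first term on the right-hand side of \eqref{eq_decomposition} has then a norm in $L^1 (0, 1)$ of at most $C (\Lambda \delta^2 + \Lambda^2 \kappa \delta)$.

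For the second term, we write $\omega = \dd (\hat t_1 \, \dd \hat t_2)$ and we integrate by parts. Since $\hat t_1$ is bounded and $w - \delta z$ vanishes on $\Sset^1$, Poincar\'e's inequality gives
\[
 \Bigl\lvert \int_{\Bset^2} \zeta (w - \delta z) \, b_z^* \omega \Bigr\rvert \le C \norm{D_y w (\cdot, z)}_{L^2 (\Bset^2)} \norm{D b_z}_{L^2 (\Bset^2)}.
\]
By Lemma~\ref{lemma_linear}, its norm in $L^1 (0, 1)$ is at most $C \Lambda^{3/4} \kappa^{1/2} \delta$. The third term is controlled by \eqref{eq_Y}. Since $\kappa^{1/2} = \delta^{1/8}$, we have proved that
\begin{equation}
\label{eq_X_linear}
 \int_0^1 \abs{X (z) - \delta z Y_0} \dif z \le C \Lambda^2 \delta^{9/8}.
\end{equation}

Let $N$ be the number of singular points in $B^2_{1/2} \times [\frac{1}{3}, \frac{2}{3}]$. Their heights cut $[\frac{1}{3}, \frac{2}{3}]$ into at most $N + 1$ intervals on which \eqref{eq_X_constant} holds. On an interval $I$, the distance in $L^1 (I)$ from the function $z \mapsto z$ to the constants is $\abs{I}^2/4$. By the Cauchy--Schwarz inequality, we get
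\[
 \int_{1/3}^{2/3} \abs{X (z) - \delta z Y_0} \dif z \ge \frac{\delta \abs{Y_0}}{36 (N + 1)} - C \Lambda^{1/2} \delta^2.
\]
Since $\abs{Y_0} \ge c/\Lambda$ by Proposition~\ref{proposition_discs} (f), the comparison with \eqref{eq_X_linear} yields $N + 1 \ge c \Lambda^{-3} \delta^{-1/8}$. The conclusion follows, as $\delta$ decays faster than every power of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_lower}]
The set $B^2_{1/2} \times [\frac{1}{3}, \frac{2}{3}]$ is covered by a fixed number of balls of radius $\frac{1}{16}$ centred in it. By Proposition~\ref{proposition_jumps}, one of them, $B_{1/16} (a)$, contains at least $c \, e^{L/18}$ singular points of $u$. We have $B_{1/4} (a) \subset Z$, and $\int_Z \abs{Du}^2 \le C \Lambda$ by \eqref{eq_energy_u0}. By Fubini's theorem, there is a radius $r \in (\frac{1}{8}, \frac{1}{4})$ such that the sphere $\partial B_r (a)$ avoids $\sing u$ and
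\[
 \int_{\partial B_r (a)} \abs{Du}^2 \le C_1 k \ln k,
\]
where $C_1$ does not depend on $k$. The map $x \in \Bset^3 \mapsto u (a + rx)$ is minimizing, its trace is smooth and has energy at most $C_1 k \ln k$, and it has at least $c \, e^{L/18}$ singular points in $B_{1/2}$. Given $E$ large, we take for $k$ the largest integer such that $C_1 k \ln k \le E$. Then $L \ge c k/\ln k \ge c E/(\ln E)^2$, which proves the theorem.
\end{proof}

\end{document}
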